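\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathscr{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Ig}{Ig}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\vol}{vol}
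\newcommand{\disc}{\mathrm{disc}}
\newcommand{\el}{\mathrm{ell}}
\newcommand{\cris}{\mathrm{cris}}

\begin{document}

\title{Ramanujan conjecture and stable trace formula in regular weight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\pi$ be a discrete automorphic representation of a connected reductive group $G$ over $\Q$, whose Archimedean component is a discrete series with regular highest weight. We prove that $\pi_p$ is tempered for all but finitely many $p$, provided that $G$ has no simple factor of type $E_8$ and that $\pi$ is trivial on the center of each factor of type $E_7$. We assume neither genericity nor any condition at a finite place. In particular, the result holds for all groups of type $F_4$ and $E_6$ and for all adjoint groups of type $E_7$.
\end{abstract}

\section{Introduction}

Fix a connected reductive group $G$ over $\Q$, an open compact subgroup $K$ of $G(\A_f)$, and a discrete series representation $\pi_\R$ of $G(\R)$. Write $A_G$ for the split component of the center. The space
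\[
\Hom_{G(\R)}\bigl(\pi_\R,\ L^2_{\disc}(G(\Q)A_G(\R)^0\backslash G(\A)/K)\bigr)
\]
has finite dimension $m_{\disc}(\pi_\R,K)$, and each Hecke operator $h$ acts on it by an operator $R_{\disc}(\pi_\R,h)$. There are two classical problems about these operators. One is to compute their traces. The other is to bound their eigenvalues.

\bigskip
Assume that the highest weight attached to $\pi_\R$ is regular. Arthur \cite{A2} computed the sum of the traces over the $L$-packet of $\pi_\R$, and Peng \cite{P} used the stable trace formula to separate the members of the packet. These formulas are finite sums over conjugacy classes, and estimating them term by term does not give the expected bound. The expected bound comes from Arthur's conjectures \cite{A3}. A regular highest weight leaves no room for an Arthur $SL_2$, so every automorphic representation with component $\pi_\R$ should be tempered at the finite places. This is the Ramanujan conjecture in regular weight. The Saito--Kurokawa lifts show that regularity cannot be dropped.

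For $GL_2$ the conjecture is Deligne's theorem. For classical groups, temperedness is obtained by transfer to $GL_n$ \cite{A5} and the cohomology of unitary Shimura varieties; see Shin \cite{S1}, Clozel \cite{Cl} and Caraiani \cite{Ca}. Kret and Shin \cite{KS} treated $GSp_{2n}$ under a Steinberg hypothesis, by passing to an inner form with a compact Shimura variety. Our strategy is closest to theirs. Gan, Shin and Takanashi \cite{GST} have constructed the weak transfer from $G_2$ to $GL_8$. Over function fields there are recent results for all split adjoint simple groups \cite{O}. Over number fields we know of no earlier proof of the conjecture, even at almost all places, for groups of type $F_4$, $E_6$ or $E_7$.

\bigskip
We shall prove it at almost all places for these groups, with a restriction on the center in type $E_7$. Stable multiplicities are not known to be positive for a general group, and this usually prevents one from deducing functorial transfers from the trace formula. However, they are positive on a minimal counterexample. This gives the following reduction, which is proved in Sections \ref{sec:tr} and \ref{sec:main}.

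\begin{proposition}
A counterexample to the Ramanujan conjecture at almost all places, in regular weight, on a group of type $F_4$ produces one on a group of type $E_6$. A counterexample on a group of type $E_6$ produces one on an adjoint group of type $E_7$.
\end{proposition}

Groups of type $E_7$ have Shimura varieties, but these are not of abelian type, so the point counting theorem of Kisin, Shin and Zhu \cite{KSZ} does not apply. Integral models at large primes were constructed by Bakker, Shankar and Tsimerman \cite{BST} and by Madapusi and Youcis \cite{MY}. Uniformization and point counting for these models are announced in \cite{MY} as forthcoming work of Lee and Madapusi. We do not use that work, and we prove the case that we need. The notation is explained in Sections \ref{sec:iso} and \ref{sec:frob}.

\begin{theorem}\label{thm:introfrob}
Consider a compact Shimura variety of adjoint type $E_7$ and a large prime $p$ as in Section \ref{sec:iso}. If $h$ is supported on strongly regular elements at one place, then for large $j$
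\[
\sum_i(-1)^i\tr\bigl(\Phi_{\mathfrak p}^j\times h\mid H^i(\Sh,V)^{K_p}\bigr)=\sum_{H}\iota(G,H)\,ST^H_{\el}(f^H).
\]
\end{theorem}

The difficulty is to construct $p$-isogenies modulo $p$ without a moduli interpretation. We obtain them by reducing Hecke correspondences. To see that the result is well defined, we specialize to a point with a finite Hecke orbit, as Chai did in \cite{Ch}, and apply Margulis's theorems to its stabilizer. We then obtain our main theorem.

\begin{theorem}\label{thm:main}
Let $G$ be a connected reductive group over $\Q$ with no simple factor of type $E_8$. Let $\pi$ be a unitary discrete automorphic representation of $G(\A)$ such that $\pi_\infty$ is a discrete series with regular highest weight. Assume that the pullback of $\pi$ to the simply connected cover of each simple factor of type $E_7$ has trivial central character. Then $\pi_p$ is tempered for all but finitely many $p$.
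\end{theorem}

The condition in type $E_7$ is automatic if $G$ is adjoint. Groups over totally real fields are included by restriction of scalars. The theorem gives the Ramanujan bound for the traces computed in \cite{A2} and \cite{P}.

\begin{corollary}\label{cor:bound}
Suppose that $G$ has no factor of type $E_8$, that its factors of type $E_7$ are adjoint, and that $\pi_\R$ has regular highest weight. For all but finitely many $p$ and every $h\in C_c(K_p\backslash G(\Q_p)/K_p)$,
\[
\|R_{\disc}(\pi_\R,h)\|\le\|h\|_{\mathrm{reg}},\qquad
|\tr R_{\disc}(\pi_\R,h)|\le m_{\disc}(\pi_\R,K)\,\|h\|_{\mathrm{reg}},
\]
where $\|h\|_{\mathrm{reg}}$ is the norm of convolution by $h$ on $L^2(G(\Q_p))$.
\end{corollary}

We do not determine the finite set of excluded primes. We do not treat $E_8$, which has no Shimura variety and is not an endoscopic group of a group that has one. We also do not treat nontrivial central characters in type $E_7$, because Lemma \ref{lem:rigid} uses the triviality of the center. Several results that we quote are recent preprints, in particular \cite{GST}, \cite{HD} and \cite{MY}.

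\bigskip
The paper is organized as follows. Section \ref{sec:pre} recalls the stable trace formula and proves the positivity mentioned above. Section \ref{sec:tr} transfers counterexamples between groups. Section \ref{sec:iso} constructs the isogenies, and Section \ref{sec:frob} proves Theorem \ref{thm:introfrob}. In Section \ref{sec:main} we combine these results with Deligne's purity theorem.

\section{Preliminaries and the stable trace formula}\label{sec:pre}

\subsection{Notation}
Throughout, $F$ is a totally real field and $F_\infty=F\otimes\R$. Automorphic representations are unitary. If a group has a split center or is a $z$-extension, we fix a unitary central character and omit it from the notation. Discrete series are understood modulo the center. A group is \emph{classical} if its simple factors are of type $A$, $B$, $C$ or $D$, triality forms included.

Let $H$ be a connected reductive group over $F$. An infinitesimal character $\chi$ of $H(F_\infty)$ is \emph{very regular} if
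\[
\langle\chi,\alpha^\vee\rangle\in\Z\setminus\{0,1,-1\}\quad\text{for every root }\alpha .
\]
A discrete series has regular highest weight exactly when its infinitesimal character is very regular. A \emph{class} $c=(c_v)$ is a family of Satake parameters, taken up to equality at almost all places. It is \emph{tempered} if $c_v$ is bounded for almost all $v$. A pair $(\chi,c)$ \emph{occurs on} $H$ if it is attached to a discrete automorphic representation of $H$. We consider the following property of $H$.
\begin{itemize}
\item[(R)] Every discrete automorphic representation of $H$ whose Archimedean component is a discrete series with very regular infinitesimal character has a tempered class.
\end{itemize}

\subsection{The discrete part of the trace formula}
Let $G$ be quasi-split over $F$, and assume that $G(F_\infty)$ has discrete series. Let $\theta$ be an $F$-automorphism of finite order which preserves an $F$-pinning. We allow $\theta=1$. Write $\widetilde G$ for the $K$-space attached to $G\rtimes\theta$ \cite[VI.1.16]{MW}. Its components are twisted spaces under inner forms of $G$. Endoscopic groups are replaced by $z$-extensions when necessary, with unitary auxiliary data. Thus a class on an endoscopic group is tempered if and only if its image is tempered. A \emph{descendant} of a group is a group reached from it by a nonempty chain of proper elliptic endoscopic groups.

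We use the following two theorems. The first is the stabilization of the discrete part of the trace formula, due to Arthur \cite{A4} and M\oe glin--Waldspurger \cite[X.8.1]{MW}, and unconditional by \cite{HD}:
\begin{equation}\label{eq:stf}
I^{\widetilde G}_{\chi,c}(f)=\sum_{H\in\mathcal E_{\el}(\widetilde G)}\iota(\widetilde G,H)\,S^H_{\chi,c}(f^H),\qquad \iota(\widetilde G,H)>0 .
\end{equation}
Here and below, the subscript selects the terms of $I_{\disc}$ or $S_{\disc}$ whose infinitesimal character and class map to $(\chi,c)$. For $\theta=1$ the identity also holds for every inner form of $G$.

The second is the vanishing theorem of Gan, Shin and Takanashi \cite[Theorem A]{GST}, which extends \cite[Proposition 3.5.1]{A5}. Let $a_H(\pi)\ge0$ be coefficients indexed by $H\in\mathcal E_{\el}(\widetilde G)$ and by irreducible unitary representations $\pi$ of $H(\A_F)$, with finitely many nonzero terms for each Hecke type. Then
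\begin{equation}\label{eq:van}
\sum_H\sum_\pi a_H(\pi)\tr\pi(f^H)=0\ \text{ for all }f\quad\Longrightarrow\quad\text{all }a_H(\pi)=0 .
\end{equation}
We only apply this when each inner sum is stable.

\begin{lemma}\label{lem:real}
Let $\chi$ be very regular for $G$. Let $H$ be an inner form of $G$, an elliptic endoscopic group of $\widetilde G$, or a descendant of such a group. Every irreducible unitary representation of $H(F_\infty)$ whose infinitesimal character maps to $\chi$ is a discrete series.
\end{lemma}

\begin{proof}
The roots of $\widehat H$ are restrictions of roots of $\widehat G$, so the infinitesimal character on $H$ is very regular. By Salamanca-Riba's theorem \cite{SR}, a unitary representation with regular integral infinitesimal character is a module $A_{\mathfrak q}(\lambda)$. Its infinitesimal character takes the value $1$ on the simple coroots of the Levi factor of $\mathfrak q$. Hence $\mathfrak q$ is a Borel subalgebra, and the representation is tempered.

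Let $\varphi$ be the image in ${}^LG$ of its parameter at a real place. Modulo the center we have $\varphi(z)=z^\chi\bar z^{-\chi}$ for $z\in\C^\times$. So $\varphi(j)$ normalizes a maximal torus and sends $\chi$ to $-\chi$. Since $\chi$ is regular and $G$ has discrete series, $\varphi(j)$ acts by $-1$ on the roots. The centralizer of $\varphi$ is therefore finite modulo the center, and the parameter for $H$ is discrete.
\end{proof}

A discrete series is not a constituent of a representation unitarily induced from a proper parabolic subgroup. So proper Levi subgroups do not contribute, and for $H$ and $\chi$ as in the lemma
\begin{equation}\label{eq:pos}
I^H_{\chi,c}=\sum_{\pi\mapsto(\chi,c)}m_{\disc}(\pi)\tr\pi .
\end{equation}
For the same reason $I^{\widetilde G}_{\chi,c}=0$ unless $(\chi,c)$ occurs on an inner form of $G$.

\begin{lemma}\label{lem:pos}
Let $\chi$ be very regular and let $c$ be non-tempered. Let $H\in\mathcal E_{\el}(\widetilde G)$, and suppose that all descendants of $H$ satisfy \textup{(R)}. Then $S^{H'}_{\chi,c}=0$ for every descendant $H'$, and $S^H_{\chi,c}=I^H_{\chi,c}$. If $\theta=1$, $H=G$, and $(\chi,c)$ occurs on an inner form of $G$, then it occurs on $G$.
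\end{lemma}

\begin{proof}
For a descendant $H'$ we have $I^{H'}_{\chi,c}=0$, by \eqref{eq:pos} and (R). Induction on the dimension in \eqref{eq:stf} gives $S^{H'}_{\chi,c}=0$, and then $S^H_{\chi,c}=I^H_{\chi,c}$. In the last case, the nonzero distribution \eqref{eq:pos} on the inner form is the transfer of $S^G_{\chi,c}=I^G_{\chi,c}$.
\end{proof}

This way of obtaining positivity is used in \cite[\S3.5]{A5}, \cite{S2} and \cite{GST}.

\subsection{Central isogenies}

\begin{lemma}\label{lem:isog}
Suppose that $H(F_\infty)$ has discrete series. Let $H'\to H$ be the simply connected cover of the derived group, with kernel $Z$. Consider only pairs with very regular infinitesimal character.
\begin{enumerate}
\item If a pair occurs on $H$, its image occurs on $H'$. One of the two classes is tempered if and only if the other is.
\item Suppose that $H$ has anisotropic center and that $Z=1$ or $\mu_2$. A pair which occurs on $H'$, in a representation trivial on $Z(\A_F)$, is the image of a pair which occurs on $H$.
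\end{enumerate}
\end{lemma}

\begin{proof}
The representations in question are tempered at infinity, so they are cuspidal \cite{W}. For (1), pull back a cusp form which is nonzero at the identity. The statement on temperedness holds because central characters are unitary.

For (2), let $N$ be the image of $H'(\A_F)$. The Hasse principle for $Z$ shows that $N\cap H(F)$ is the image of $H'(F)$. The group $H(F)N$ is closed and normal in $H(\A_F)$, with compact abelian quotient. The subspace of $L^2_{\mathrm{cusp}}(H(F)\backslash H(F)N)$ belonging to the given pair is stable under $H(F)N$. Inducing it gives a nonzero subrepresentation of the cuspidal spectrum of $H$, and we take an irreducible summand.
\end{proof}

\section{The transfer of non-tempered classes}\label{sec:tr}

\begin{proposition}\label{prop:tw}
Suppose that the descendants of every $H\in\mathcal E_{\el}(\widetilde G)$ satisfy \textup{(R)}. Let $(\chi,c)$ be the image of a pair which occurs on some $H\in\mathcal E_{\el}(\widetilde G)$. If $\chi$ is very regular and $c$ is not tempered, then $(\chi,c)$ occurs on an inner form of $G$.
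\end{proposition}

\begin{proof}
Otherwise the left side of \eqref{eq:stf} is zero. By Lemma \ref{lem:pos} and \eqref{eq:pos}, the right side has nonnegative coefficients, not all zero. This contradicts \eqref{eq:van}.
\end{proof}

We shall apply this to the endoscopic group with $\widehat H=(\widehat G^{\widehat\theta})^0$, in three cases:
\begin{enumerate}
\item $G=\Res_{F'/F}H$, where $F'/F$ is cyclic and totally real and $\theta$ generates its Galois group;
\item $G=\mathrm{Spin}_8$ is split, $\theta$ is triality, and $H=G_2$;
\item $G$ is the simply connected group ${}^2E_6$ attached to a CM extension of $F$, $\theta$ has order two, and $H=F_4$.
\end{enumerate}
In each case $G(F_\infty)$ has discrete series, and every root of $\widehat G$ restricts to a root of $\widehat H$. Hence very regular infinitesimal characters have very regular images.

\begin{proposition}\label{prop:e6}
Assume \textup{(R)} for classical groups and for adjoint groups of type $E_7$. Then \textup{(R)} holds for simply connected groups of type $E_6$.
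\end{proposition}

\begin{proof}
Suppose that there is a counterexample. The descendants of $E_6$ are classical, so by Lemma \ref{lem:pos} there is one on the quasi-split form. Since this form has discrete series, it is attached to a CM extension $F^c/F$.

Let $G$ be split and simply connected of type $E_7$, with center $Z=\mu_2$, and take $\theta=1$. The adjoint group $\widehat G$ contains an involution whose centralizer has two components, the identity component being a Levi subgroup of type $E_6$. Together with $F^c$ it defines an elliptic endoscopic group $H$. Its derived group is our group of type $E_6$, and its abelianization is the norm one torus $U$ of $F^c/F$. The map $Z\to U$ is injective, because the minuscule coweight generates $\pi_1(\widehat G)$.

Extend the counterexample to a representation $\pi$ of $H$ by Lemma \ref{lem:isog}. Endoscopic transfer multiplies characters of $Z(\A_F)$ by a fixed automorphic character. We may twist $\pi$ by an automorphic character of $U$ with any prescribed restriction to $Z(F)\backslash Z(\A_F)$, and with arbitrarily large infinity type at every real place. So we can arrange that the image $(\chi,c)$ of $\pi$ has very regular $\chi$, and that $\pi$ contributes to the part of \eqref{eq:stf} with trivial central character. We keep only this part.

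Its left side vanishes, by Lemma \ref{lem:isog}(2) and (R) for adjoint $E_7$. Fix a real place, and let $\varphi$ be the discrete parameter given by $\chi$ there. At this place, each term on the right is a combination of the distributions
\[
\sum_{\sigma\in\Pi_\varphi}\langle s,\sigma\rangle\tr\sigma,\qquad s\in\mathcal S_\varphi .
\]
We have $s=1$ for the term of $G$, and $s\ne1$ for the proper endoscopic groups. These distributions are linearly independent on the $K$-group \cite{Sh}. Hence the sum over the proper endoscopic groups vanishes by itself. Their descendants are classical. By Lemma \ref{lem:pos} this sum has nonnegative coefficients, and the coefficient of $\pi$ is positive. This contradicts \eqref{eq:van}.
\end{proof}

\section{Isogenies on Shimura varieties of type $E_7$}\label{sec:iso}

\subsection{Integral models}
In this section and the next, $G_0$ is an adjoint group of type $E_7$ over $F$ which is split at all finite places. At each real place it is compact or Hermitian, and both cases occur. Let $G=\Res_{F/\Q}G_0$. Let $(G,X)$ be its Shimura datum, with cocharacter $\mu$ and reflex field $E$. The Shimura varieties are projective, and their limit $\Sh$ satisfies $\Sh(\C)=G(\Q)\backslash X\times G(\A_f)$.

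Let $p$ be an odd prime which is unramified in $F$. Fix an embedding $\overline\Q\to\overline\Q_p$. It determines a place $\mathfrak p$ of $E$, with residue field of order $q=p^r$, and a map from the real places of $F$ to the places above $p$. We assume that
\begin{equation}\label{eq:legs}
\text{the Hermitian real places map to distinct places above }p .
\end{equation}
Let $\cG$ be a reductive model of $G$ over $\Z_p$ and $K_p=\cG(\Z_p)$. Put $k=\overline{\mathbb F}_p$, $W=W(k)$ and $L=W[1/p]$, with Frobenius $\sigma$. We identify $\overline L$ with $\C$ over $\overline\Q$. Signs are normalized as in \cite{KSZ}, and we put $\upsilon=-\mu$. For $p$ outside a finite set we have the following facts.

\medskip
(a) \emph{Models} \cite{BST}, \cite[\S\S1.1--1.4]{MY}. The varieties $\Sh_{K_pK^p}$, for small $K^p$, have smooth projective models over $\mathcal O_{E_{\mathfrak p}}$. They form a tower $\cS$ with finite \'etale transition maps and an action of $G(\A_f^p)$. The completion of $\cS$ has a formally \'etale map to the stack of $(\cG,\upsilon)$-apertures of \cite{GM}, and the maps to the truncated stacks are smooth. The \'etale realization of this aperture is the canonical $K_p$-torsor. \'Etale realization is fully faithful over normal flat bases, so the aperture is $G(\A_f^p)$-equivariant.

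\medskip
(b) \emph{Crystals} \cite{GM}. Over a perfect ring $R$, an aperture is a $\cG$-torsor over $W(R)$ with a Frobenius of type $\upsilon$. We call this a crystal, and write $\cD_x$ for the crystal at $x\in\cS(k)$. The crystals in the isocrystal defined by $b\in G(L)$ form the set
\[
X(b)=\{g\in G(L)/\cG(W):\ g^{-1}b\sigma(g)\in\cG(W)p^{\upsilon}\cG(W)\}.
\]
We only consider $b$ for which it is nonempty. Write $J_b$ for the automorphism group of the isocrystal, and $\nu_b$ for its Newton cocharacter.

By the deformation theory of apertures, the canonical bundle of the special fiber comes from the stack of $G$-zips. So it is torsion on each Ekedahl--Oort stratum. It is also ample for large $p$, since it is ample in characteristic zero. Hence, at finite level,
\begin{equation}\label{eq:EO}
\text{a closed subset of the special fiber which lies in one stratum is finite.}
\end{equation}

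\medskip
(c) \emph{Lifts}. Let $\cM(b)$ be the set of pairs $u=(\rho,\iota)$. Here $\rho$ is a germ, on open subgroups of $\Gal(\overline L/L)$, of a crystalline homomorphism to $G(\Q_p)$ of Hodge type $\upsilon$, and $\iota$ identifies $D_{\cris}(\rho)$ with the isocrystal $b$. The group $J_b(\Q_p)$ acts on the left and $G(\Q_p)$ acts on the right. Viewed as a germ with values in $K_p$, each $\rho$ is the realization of a unique aperture over the integers of a finite extension of $L$ \cite{BS}, \cite{IKY1}, \cite{IKY2}. Its special fiber is a point $\spe(u)\in X(b)$.

For $x\in\Sh(\overline L)$, let $\rho_x$ be the germ given by the Galois action on the level structure at $p$. For $y\in X(b)$ and $u=(\rho,\iota)$ put
\[
\Ig(y)=\{(x,\ \cD_x\simeq y):x\in\cS(k)\},\qquad \Ig(u)=\{x\in\Sh(\overline L):\rho_x=\rho\}.
\]
By properness, formal \'etaleness and full faithfulness, reduction is a $G(\A_f^p)$-equivariant bijection
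\begin{equation}\label{eq:ST}
\Ig(u)\simeq\Ig(\spe(u)).
\end{equation}

\medskip
(d) \emph{Hecke correspondences}. For $g\in G(\Q_p)$, let $Y_g$ be the normalization of $\cS\times\cS$ in the Hecke correspondence of $g$. At finite level it is normal, flat, and finite over $\cS\times\cS$. Its prime-to-$p$ tower is pulled back from either projection. Homomorphisms of shtukas extend uniquely from the generic fiber of a normal flat scheme of finite type \cite[Theorem 2.7.7]{PR}. Apply this in the adjoint representation to a multiple of $g$. We obtain a $G(\A_f^p)$-equivariant isomorphism between the two $G$-isocrystals on the perfection of the special fiber of $Y_g$.

We call a $k$-point of some $Y_g$ a \emph{link}. It gives two points $x,x'\in\cS(k)$ and an isomorphism $\cD_{x'}[1/p]\simeq\cD_x[1/p]$. Every link is the reduction of a pair $(\tilde x,\tilde xg)$, and the isomorphism is then induced by $g$ on $D_{\cris}$. By \eqref{eq:EO}, only finitely many links in $Y_g$ have a given $x$ and a given image of $\cD_{x'}$ in $\cD_x[1/p]$.

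\begin{lemma}\label{lem:cm}
Let $T_p$ be a maximal torus of $J_b$. Let $\upsilon'$ be a cocharacter of $T_p$ which is conjugate to $\upsilon$ and has Galois average $\nu_b$. There are $u\in\cM(b)$, with Hodge filtration defined by $\upsilon'$, and an embedding $t\mapsto t_u$ of $T_p$ in $G_{\Q_p}$, such that $tu=ut_u$ for $t\in T_p(\Q_p)$.
\end{lemma}

\begin{proof}
The Harder--Narasimhan filtration of the filtered $G$-isocrystal $(b,\upsilon')$ is stable under $T_p$. So it is defined by a rational cocharacter of the split part of $T_p$. This pairs to zero with $\upsilon'-\nu_b$, so the filtration is trivial and $(b,\upsilon')$ is weakly admissible. It is therefore admissible \cite{CF}. The resulting $G$-torsor over $\Q_p$ is trivial, because $b$ and $\upsilon$ have the same Kottwitz invariant \cite{Wi}. A trivialization gives $u$, and $t_u$ is the automorphism of $\rho$ induced by $t$.
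\end{proof}

The representation $\rho$ in this lemma takes values in the torus. A germ of an abelian crystalline representation is determined by its Hodge--Tate cocharacter. So if a special point $x=[h,g]$ has this torus at $p$, Shimura reciprocity gives
\begin{equation}\label{eq:recip}
\rho_x=\rho\quad\Longleftrightarrow\quad \mu_h=-\upsilon' ,
\end{equation}
where the tori are identified by $g_p$ and by $t\mapsto t_u$.

\subsection{Existence of links}

\begin{lemma}\label{lem:link}
Let $x\in\cS(k)$ and let $y'$ be a crystal in $\cD_x[1/p]$. There is a link from $x$ to a point $x'$ which carries $\cD_{x'}$ to $y'$.
\end{lemma}

\begin{proof}
By \eqref{eq:legs}, a crystal is a product over $v\mid p$ of torsors under the split group $G_0$, with a $\sigma^{[F_v:\Q_p]}$-linear Frobenius whose type is minuscule or zero. In this proof we use that description. Put $\cK=\prod_{v\mid p}G_0(W)$, let $o$ be the base point of $\prod_vG_0(L)/\cK$, and regard $\upsilon$ as a cocharacter of the product of the split tori. Let the dominant cocharacter $\lambda$ be the relative position of $\cD_x$ and $y'$. The pairs $(x,y')$ with this relative position form a perfect scheme $I_\lambda$.

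We claim that the ordinary pairs are dense in $I_\lambda$. Trivialize $\cD_x$ so that $y'=p^\lambda o$. The Frobenius is then an element of
\[
D_\lambda=\cK p^\upsilon\cK\cap p^\lambda\cK p^\upsilon\cK p^{-\lambda}.
\]
Put $\cK_\lambda=\cK\cap p^\lambda\cK p^{-\lambda}$. We have
\begin{equation}\label{eq:D}
D_\lambda=\bigcup_\nu\cK_\lambda\,\cK_{\lambda+\nu}\,p^\nu\,\cK_\lambda ,
\end{equation}
where $\nu$ runs over the Weyl conjugates of $\upsilon$ for which $\lambda+\nu$ is dominant.

The right side is clearly contained in the left. Conversely let $b\in D_\lambda$. At each of $o$ and $p^\lambda o$, the group $\cK_\lambda$ acts on the minuscule neighbors through a parabolic subgroup. By the Bruhat decomposition we can write
\[
bp^\lambda o=k_1p^{\lambda+\nu}o,\qquad b^{-1}o=k_2p^{-\nu'}o,\qquad k_1,k_2\in\cK_\lambda ,
\]
with $\nu,\nu'$ conjugate to $\upsilon$ and dominant for the centralizer of $\lambda$. As $\upsilon$ is minuscule, $\lambda+\nu$ and $\lambda+\nu'$ are dominant. Both are the relative position of $o$ and $bp^\lambda o$, so $\nu=\nu'$. Now $k_1^{-1}bk_2p^{-\nu}$ fixes $o$ and $p^{\lambda+\nu}o$. This proves \eqref{eq:D}.

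Each set on the right of \eqref{eq:D} is irreducible and contains the ordinary element $p^\nu$. Being ordinary is an open condition, so ordinary elements are dense in $D_\lambda$. All these conditions depend only on a finite truncation. The maps from $\cS_k$ to the stacks of truncated displays are smooth, by (a) and \cite{GM}, and hence universally open. The claim follows.

Suppose now that $b=p^\upsilon$ is ordinary. Then $J_b(\Q_p)$ acts transitively on $X(b)$ \cite{K4}. It also preserves the admissible filtration defined by $\upsilon$. Thus there is $u\in\cM(b)$ with $mu=um_u$ for all $m\in J_b(\Q_p)$. Any two points of $X(b)$ are therefore of the form $\spe(u')$ and $\spe(u'g)$. If their relative position is $\lambda$, then $g$ lies in a fixed finite union of double cosets. By \eqref{eq:ST}, every ordinary point of $I_\lambda$ comes from one of finitely many $Y_g$. These are proper, so every point of $I_\lambda$ does.
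\end{proof}

\subsection{Points with a finite Hecke orbit}
Fix a place $w\nmid p$ of $F$. Put $G_w=G_0(F_w)$, and choose a small level $K^p=K_wK^{p,w}$. It acts freely on $\cS(k)$.

\begin{lemma}\label{lem:rigid}
Let $\Lambda\subset G_w\times K^{p,w}$ project isomorphically onto a cocompact lattice of $G_w$. Let $y\in X(b)$ and $\eta,\eta'\in\Ig(y)$. Suppose that $\Lambda$ fixes the underlying points of $\eta$ and $\eta'$, and acts on their crystals through the same homomorphism $\Lambda\to\Aut(y)$. Then $b$ is basic and $\eta=\eta'$.
\end{lemma}

\begin{proof}
For each finite place $v$ we have a homomorphism $\psi_v$ on $\Lambda$. It takes values in $G_0(F_v)$ if $v\nmid p$, and in the factor $J_{b,v}(F_v)$ of $J_b(\Q_p)$ if $v\mid p$. We may replace $\Lambda$ by subgroups of finite index.

We use Margulis's theorems \cite[Chapters VIII and IX]{M}. There are a number field $F_0$, a place $w_0$, and an adjoint group $I$ of type $E_7$ over $F_0$ with $I(F_{0,w_0})=G_w$, such that $\Lambda$ is a $w_0$-arithmetic subgroup of $I(F_0)$. Its commensurator in $G_w$ is $I(F_0)$. In any linear representation in characteristic zero, the connected Zariski closure of $\Lambda$ is semisimple with all factors of type $E_7$. So $\psi_v$ either has finite image or is Zariski dense in an adjoint group of type $E_7$. In the second case it extends to $I(F_0)$, through an embedding $F_0\to F_v$ and an isomorphism of algebraic groups, and $b_v$ is basic if $v\mid p$. We may assume that the $\psi_v$ with $v\mid p$ and finite image are trivial.

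By strong approximation, the closure of $\Lambda$ is open in any finite product of groups $I(F_{0,v_0})$ with $v_0$ finite and different from $w_0$. So we can choose $\gamma\in\Lambda$ of infinite order such that $\psi_v(\gamma)$ lies in an elliptic maximal torus for every $v\mid p$ with $\psi_v$ nontrivial. For this we use tori on which inertia acts by $-1$, since they remain elliptic over $F_v$. Apply Lemma \ref{lem:cm} in these factors, and choose any lift in the others. We obtain $u\in\cM(b)$ on which $\gamma$ acts as an element $\gamma_p\in G(\Q_p)$.

Put $y_1=\spe(u)$. Lemma \ref{lem:link} gives $u_0$ and $g$ with $\spe(u_0)=y$ and $\spe(u_0g)=y_1$. Hence we have bijections
\[
\Ig(y)\simeq\Ig(u_0)\simeq\Ig(u_0g)\simeq\Ig(y_1)\simeq\Ig(u).
\]
Let $\eta_1,\eta_1'\in\Ig(y_1)$ and $\tilde x,\tilde x'\in\Ig(u)$ be the images of $\eta,\eta'$. The $\Lambda$-orbit of $y_1$ is finite, since $\Aut(y)$ is compact. By the finiteness in (d), a subgroup $\Lambda_1$ of finite index fixes both links. So $\eta_1,\eta_1'$ satisfy the hypothesis of the lemma for $\Lambda_1$. Replace $\gamma$ by a power in $\Lambda_1$. Then $\gamma_f=(\gamma_p,\gamma)$ fixes $\tilde x$ and $\tilde x'$.

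It follows that $\gamma_f$ is conjugate to an element $\gamma_0\in G_0(F)$, which has infinite order. Therefore no $\psi_v$ has finite image, and $b$ is basic.

\medskip
We repeat the construction with two more conditions on $\gamma$. First, for each conjugacy class of the Weyl group, $\psi_v(\gamma)$ is a regular element of the corresponding unramified torus at some auxiliary place with $F_v=\Q_\ell$. Second, consider the values of the roots on $\gamma$ under all embeddings of $F_0$. We require that neither these values nor their pairwise ratios be roots of unity. The first condition is open at finitely many places. The second excludes a proper Zariski closed subset of $\Res_{F_0/\Q}I$, since the roots of unity which can occur have bounded degree. So both can be met, and they remain true for powers of $\gamma$.

The centralizer $T$ of $\gamma_0$ is now a torus over $F$. Its Galois group meets every class of the Weyl group, and so is the whole Weyl group. By Klyachko's theorem \cite{Kl}, such a torus in an adjoint simple group satisfies weak approximation and $\ker^1(F,T)=1$.

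Write $\tilde x=[h,g]$ and $\tilde x'=[h',g']$, with $\gamma_0=g\gamma_fg^{-1}$ and $\gamma_0'=g'\gamma_fg'^{-1}$ rational. By \eqref{eq:recip}, the cocharacters $\mu_h$ and $\mu_{h'}$ correspond under the canonical isomorphism of centralizers. So $(\gamma_0,h)$ and $(\gamma_0',h')$ are conjugate under $G(\R)$, because geometric conjugacy is conjugacy in the compact stabilizer of $h$. Since $\ker^1(F,T)=1$, they are conjugate under $G(\Q)$. Thus $\tilde x'=\tilde xt$, where $t$ belongs to the centralizer $T(\A_{F,f})$ of $\gamma_f$. The subgroup $T(F)$ fixes $\tilde x$. By weak approximation we may assume that $t_p$ is close to $1$. We regard $t$ as an element of $\Aut(y_1)\times G(\A_f^p)$ carrying $\eta_1$ to $\eta_1'$.

The stabilizer of $\eta_1$ in this group is discrete. It contains $\Lambda_1$ and its conjugate by $t$, both of which are bounded away from $w$ and cocompact at $w$. Hence $t$ commensurates $\Lambda_1$, and $t_w=a$ for some $a\in I(F_0)$. At every $v$, the elements $t_v$ and $\psi_v(a)$ induce the same conjugation on a Zariski dense subgroup of an adjoint group. So they are equal.

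The element $a$ commutes with $\gamma$. By the second condition and interpolation, $\Ad(a)=P(\Ad\gamma)$ for a polynomial $P$ with rational coefficients. Therefore $\Ad(t)=P(\Ad\gamma_f)$, and $t\in T(F)$. This gives $\tilde x'=\tilde x$, and $\eta'=\eta$.
\end{proof}

\subsection{Uniformization}
Let $\Phi$ be the $q$-Frobenius of the special fiber. The Frobenius of the crystal gives an isomorphism $\cD_{\Phi x}[1/p]\simeq\cD_x[1/p]$, which we call $\mathrm{Fr}$.

\begin{proposition}\label{prop:loop}
Let $x_0,\dots,x_n$ be joined by a chain of links, with composite isomorphism $\phi:\cD_{x_n}[1/p]\simeq\cD_{x_0}[1/p]$. Let $e\in\{0,1\}$. If $\phi(\cD_{x_n})=\mathrm{Fr}^e(\cD_{\Phi^ex_0})$, then $x_n=\Phi^ex_0$ and $\phi=\mathrm{Fr}^e$.
\end{proposition}

\begin{proof}
The hypothesis defines a closed subset of the special fiber of $Y_{g_1}\times_{\cS}\cdots\times_{\cS}Y_{g_n}$. The conclusion fails on an open subset of it, which is stable under $G(\A_f^p)$ and so descends to level $K^p$. Call this open subset $U$, and suppose that it is not empty.

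Take a minimal nonempty closed subset of $\overline U$ which is stable under the Hecke correspondences at $w$. By minimality each of its projections to $\cS_{K^p}$ lies in a single Ekedahl--Oort stratum. By \eqref{eq:EO} the subset is finite. Let $z$ be a point of the tower above it. The stabilizer $\Lambda$ of $z$ in $G_w\times K^{p,w}$ meets $K^p$ trivially, and has finitely many orbits on $G_w/K_w$. So Lemma \ref{lem:rigid} applies to $x_n$ and $\Phi^ex_0$, with their crystals identified by $\mathrm{Fr}^{-e}\phi$. Thus $z$ is basic, and the conclusion holds at $z$.

Choose a $k[[t]]$-point of $\overline U$ through $z$ with generic point in $U$, and lift it to the tower. Let $R$ be the completed perfection of $k[[t]]$. We have two points $x_n,\Phi^ex_0\in\cS(R)$ and an isomorphism $\alpha=\mathrm{Fr}^{-e}\phi$ of their apertures. Modulo $t$ both points equal the same constant point. So $\alpha$ modulo $t$ is an automorphism of a constant aperture over $R/t$, trivial over $k$.

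Since $z$ is basic, the isocrystal attached to the faithful adjoint representation has slope zero. In a basis fixed by Frobenius, the entries of $\alpha$ lie in
\[
B^+_{\cris}(R/t)^{\varphi=1}=\Q_p .
\]
So $\alpha$ acts trivially on this isocrystal. The ring $R/t$ is quasiregular semiperfect, and $A_{\cris}(R/t)$ is $p$-torsion free. An automorphism of an aperture over $R/t$ is therefore determined by its action on the isocrystal. Hence $\alpha\equiv1$ modulo $t$.

Formal \'etaleness now gives $x_n=\Phi^ex_0$ and $\alpha=1$ modulo every power of $t$, and so over $R$. This contradicts the choice of the generic point.
\end{proof}

By Lemma \ref{lem:link} and the case $e=0$, links define bijections $\Ig(y)\simeq\Ig(y')$ for all $y,y'\in X(b)$. These are independent of choices and compatible with composition. Write $\Ig(b)$ for the resulting set. It has a left action of $J_b(\Q_p)$ and a right action of $G(\A_f^p)$. Using the case $e=1$ as well, we obtain the following.

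\begin{theorem}\label{thm:unif}
There is a $G(\A_f^p)$-equivariant bijection
\[
\cS(k)=\coprod_{[b]}J_b(\Q_p)\backslash\bigl(X(b)\times\Ig(b)\bigr),
\]
under which $\Phi(y,\eta)=((b\sigma)^ry,\eta)$. The bijections $\Ig(u)\simeq\Ig(b)$, for $u\in\cM(b)$, are compatible with the actions of $J_b(\Q_p)$ and $G(\A_f)$.
\end{theorem}

\section{Stabilization of the Frobenius traces}\label{sec:frob}

Let $V$ be an algebraic representation of $G$, and also the associated $\ell$-adic local system. Let $h\in C_c^\infty(G(\A_f^p))$ be supported on elements which are strongly regular at one place. Write $T(j,h)$ for the left side in Theorem \ref{thm:introfrob}, where $\Phi_{\mathfrak p}$ is a geometric Frobenius. Put $n=rj$, and let $\phi_n$ be the characteristic function of $\cG(\Z_{p^n})p^\upsilon\cG(\Z_{p^n})$.

We recall the Kottwitz parameters of \cite{KSZ} for a strongly regular $\R$-elliptic $\gamma_0\in G(\Q)$ with centralizer $T$. They are triples $\mathfrak c=(\gamma_0,a,[b])$. Here $a\in H^1(\A_f^p,T)$ is the invariant of a stable conjugate $\gamma^p\in G(\A_f^p)$ of $\gamma_0$. The class $[b]\in B(T)$ has the Kottwitz invariant of $\upsilon$ in $G$, and $\gamma_0^{-1}(b\sigma)^n$ is conjugate to $\sigma^n$. This conjugation takes $b\sigma$ to $\delta\sigma$, with $\delta\in G(\Q_{p^n})$. The invariant $\alpha(\mathfrak c)$ is the sum of the local terms $a$, $\kappa_T(b)$ and $\mu_{h_0}$, where $h_0\in X$ factors through $T$.

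\begin{proposition}\label{prop:count}
For large $j$,
\[
T(j,h)=\sum_{\gamma_0}\ \sum_{\alpha(\mathfrak c)=0}|\ker^1(\Q,T)|\vol\bigl(T(\Q)\backslash T(\A_f)\bigr)\,O_{\gamma^p}(h)\,TO_\delta(\phi_n)\tr V(\gamma_0),
\]
where $\gamma_0$ runs over the stable classes of strongly regular $\R$-elliptic elements.
\end{proposition}

\begin{proof}
For large $j$, the trace is the sum of the naive local terms over the fixed points of the Frobenius--Hecke correspondence. By Theorem \ref{thm:unif}, a fixed point gives $\eta\in\Ig(b)$, $y\in X(b)$ and $\varepsilon=(\varepsilon_p,\gamma^p)\in J_b(\Q_p)\times G(\A_f^p)$ such that
\begin{equation}\label{eq:fix}
\eta\gamma^p=\varepsilon_p\eta,\qquad (b\sigma)^ny=\varepsilon_py .
\end{equation}
The element $\gamma^p$ is strongly regular at one place. Write $\Ig(b)^\varepsilon$ for the set of solutions $\eta$ of the first equation. By \cite[Lemma 1.4.9]{K1}, the second equation allows us to assume that $b=\delta\in G(\Q_{p^n})$ and that $\varepsilon_p$ is the norm of $\delta$. Its solutions $y$ are then the cosets $g\,\cG(\Z_{p^n})$ with $\phi_n(g^{-1}\delta\sigma(g))\ne0$.

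We use a standard consequence of the Iwasawa decomposition and the fact that $\upsilon$ is minuscule.
\begin{itemize}
\item[(L)] Let $MN$ be a standard parabolic subgroup, and let $\delta\in\delta_MN(\Q_{p^n})$ with $\delta_M\in M(\Q_{p^n})$. If the $\sigma$-class of $\delta$ meets the support of $\phi_n$, then the $\sigma$-class of $\delta_M$ in $M$ meets $M(\Z_{p^n})p^{\upsilon'}M(\Z_{p^n})$ for a Weyl conjugate $\upsilon'$ of $\upsilon$.
\end{itemize}

\emph{Step 1: $\varepsilon_p$ is semisimple.} Every solution $y$ of \eqref{eq:fix} gives a fixed point $(y,\eta)$ of one Frobenius--Hecke correspondence. At finite level there are finitely many of these. Each determines its crystal together with a descent to $\mathbb F_{p^n}$. So the $\sigma$-class of $\delta$ meets the support of $\phi_n$ in finitely many $\cG(\Z_{p^n})$-orbits, and hence in a compact set.

Let $\delta_s\sigma$ be the semisimple part of $\delta\sigma$. Choose a cocharacter of its centralizer which contracts the unipotent part. After conjugation, the associated parabolic subgroup is a standard one $MN$, with $\delta_s\in M$ and $\delta\in\delta_sN$. By (L) the class of $\delta_s$ meets the open support of $\phi_n$. It also lies in the closure of the class of $\delta$. By compactness the two classes coincide.

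\medskip
\emph{Step 2: lifting.} Let $T_p$ be a maximal torus of the twisted centralizer of $\delta$. It is a maximal torus of $J_b$ containing $\varepsilon_p$. Let $M$ be the centralizer of its split part, which we may assume to be standard. Then $\delta$ is basic in $M$. By (L), $\nu_b$ is the projection of some conjugate $\upsilon'$ of $\upsilon$ to the split center of $M$. Conjugating in $M$, we regard $\upsilon'$ as a cocharacter of $T_p$, with Galois average $\nu_b$.

Take $u$ as in Lemma \ref{lem:cm}. Put $\gamma_p=(\varepsilon_p)_u$ and $\gamma_f=(\gamma_p,\gamma^p)$. Theorem \ref{thm:unif} gives
\begin{equation}\label{eq:lift}
\Ig(b)^\varepsilon\simeq\{\tilde x\in\Ig(u):\tilde x\gamma_f=\tilde x\}.
\end{equation}
As this set is not empty, $\gamma_f$ is conjugate to an $\R$-elliptic element $\gamma_0\in G(\Q)$, which is strongly regular. Thus the isomorphism class of $(b,\varepsilon)$ is a Kottwitz parameter $\mathfrak c$. The centralizer of $\varepsilon$ is $T(\A_f)$, and it acts on \eqref{eq:lift} with stabilizers $T(\Q)$. Collecting the fixed points according to $\mathfrak c$, as in \cite[\S1.5]{K1}, we obtain
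\[
T(j,h)=\sum_{\gamma_0}\sum_{\mathfrak c}N(\mathfrak c)\vol\bigl(T(\Q)\backslash T(\A_f)\bigr)\,O_{\gamma^p}(h)\,TO_\delta(\phi_n)\tr V(\gamma_0),
\]
where $N(\mathfrak c)$ is the number of $T(\A_f)$-orbits in $\Ig(b)^\varepsilon$.

\medskip
\emph{Step 3: the number $N(\mathfrak c)$.} Let $\mathfrak c$ be any parameter with $TO_\delta(\phi_n)\ne0$. The construction of $u$ and the bijection \eqref{eq:lift} apply to it, with $T_p=T_{\Q_p}$. Put $\mu'=-\upsilon'$. Since $\upsilon'$ has average $\nu_b$, we have $\kappa_T(b)=\beta_p-\mu'$ for a torsion class $\beta_p\in H^1(\Q_p,T)$. This is the class of the $T$-torsor given by the filtered isocrystal $(b,\upsilon')$ \cite{Wi}. So it is the invariant of the stable conjugate $\gamma_p$ of $\gamma_0$.

There is a unique $G(\R)$-class of stable conjugates of $\gamma_0$ which fix a point of $X$ with cocharacter $\mu'$. Its invariant $\beta_\infty$ is represented by $\mu_{h_0}-\mu'$ \cite[Lemma 5.1]{K3}. By \eqref{eq:recip} and \eqref{eq:lift}, $N(\mathfrak c)$ is the number of $G(\Q)$-classes in the stable class of $\gamma_0$ with local invariants $a$, $\beta_p$ and $\beta_\infty$. The obstruction to the existence of such a class \cite[\S6]{K2} is
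\[
a+\beta_p+\beta_\infty=a+\kappa_T(b)+\mu_{h_0}=\alpha(\mathfrak c).
\]
When it vanishes there are $|\ker^1(\Q,T)|$ classes, since the adjoint group $G$ satisfies the Hasse principle.
\end{proof}

The right side of Proposition \ref{prop:count} is the point counting expression of \cite[Theorem 2]{KSZ}, whose other terms vanish for our $h$. That expression is stabilized for every Shimura datum in \cite[Theorem 3]{KSZ}. This proves Theorem \ref{thm:introfrob}:
\begin{equation}\label{eq:frob}
T(j,h)=\sum_{H\in\mathcal E_{\el}(G)}\iota(G,H)\,ST^H_{\el}(f^H).
\end{equation}
For Shimura data of abelian type, \eqref{eq:frob} is \cite[Theorem 1]{KSZ}.

We recall the properties of the functions $f^H$ that we need \cite[\S7]{K3}, \cite{KSZ}. Away from $p$ and $\infty$, $f^H$ is a transfer of $h$. At infinity it is a linear combination of averaged pseudo-coefficients of discrete series whose infinitesimal characters map to that of $V^\vee$. For the quasi-split inner form $H=G^*$ it is a nonzero multiple of one such function, and $f^{G^*}_p$ is the spherical function with
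\begin{equation}\label{eq:sat}
\tr\pi_p(f_p^{G^*})=q^{jd/2}\tr r_{-\mu}\bigl(c(\pi_p)^{rj}\bigr).
\end{equation}
Here $d=\dim X$, $c(\pi_p)$ is the Satake parameter, and $r_{-\mu}$ is the representation of the $L$-group over $E_{\mathfrak p}$ with extreme weight $-\mu$.

\section{Temperedness of the discrete spectrum}\label{sec:main}

\begin{proposition}\label{prop:main}
Let $H_0$ be a quasi-split absolutely simple group over $F$, either simply connected and classical or adjoint of type $E_7$. Suppose that \textup{(R)} holds, over all totally real fields, for classical groups whose absolutely simple factors have fewer roots than $H_0$. Then \textup{(R)} holds for every inner form of $H_0$.
\end{proposition}

\begin{proof}
If $H_0$ is adjoint of type $E_7$, centralizers of semisimple elements in $\widehat H_0$ are connected. Its proper elliptic endoscopic groups are then semisimple of rank $7$, and so classical. Thus in all cases the descendants of $H_0$ satisfy (R). The same holds for the descendants of the twisted endoscopic groups for cyclic base change, whose duals are connected centralizers in $\widehat H_0$.

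Suppose that there is a counterexample $(\chi,c)$. By Lemma \ref{lem:pos} and Proposition \ref{prop:tw}, it occurs on $H_0$, and so does its base change to any solvable totally real extension.

\medskip
\emph{Step 1: the Shimura datum.} After base change we may assume that $F\ne\Q$. If $H_0$ has type $D_4$, we may also assume that it is split. Indeed its splitting field is solvable, and is totally real because there are discrete series.

Choose a totally real biquadratic extension of $F$ which is linearly disjoint from the splitting field of $H_0$. Almost every place splits in one of its three quadratic subextensions. So one of these, say $F'$, splits infinitely many places $v$ at which $c_v$ is unbounded. We make the base change to $F'$.

Fix a real place $\tau$ of $F$. There is an inner form $H_1$ of $H_0$ over $F'$ which is quasi-split at all finite places, has the same Hermitian form at the two places above $\tau$, and is compact at the other real places. In fact the obstruction is the sum of the local invariants \cite[Proposition 2.6]{K2}. The invariants at the real places have order at most two and occur in equal pairs. In type $D_m$ we use the Hermitian form $SO(2m-2,2)$.

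In type $E_7$ put $G=\Res_{F'/\Q}H_1$. In the classical case, let $Z$ be the center of $H_1$, choose a maximal torus $T_0$ of $H_1$ which is compact at infinity, and put
\[
G=\Res_{F'/\Q}\bigl((H_1\times T_0)/Z\bigr).
\]
The center of this group is a torus which is compact at infinity, so the adjoint Shimura datum lifts to $G$. The datum is of abelian type, being of type $A$, $B$, $C$ or $D^{\R}$ \cite[2.3.10]{D1}. In both cases the Shimura varieties are projective, and $G(\A_f)\simeq G^*(\A_f)$.

By Lemma \ref{lem:isog}(2) we obtain a discrete representation $\pi^0$ of $G^*$, whose pair we again call $(\chi,c)$. Let $V^\vee$ be the algebraic representation with infinitesimal character $\chi$. Choose a large prime $p$ and a place $v\mid p$ of $F$, split in $F'$, such that $\pi^0_p$ is unramified and is not tempered above $v$. Choose the embedding $\overline\Q\to\overline\Q_p$ so that $\tau$ maps to $v$. Then \eqref{eq:legs} holds for $F'$.

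\medskip
\emph{Step 2: the test function.} Choose a place $w\nmid p$ of $F'$ where the group is split and $\pi^0$ is unramified. Let $\mathcal I$ be an Iwahori subgroup at $w$, and let $t$ be the value at a uniformizer of a regular dominant cocharacter. The element $U=1_{\mathcal It\mathcal I}$ of the Iwahori--Hecke algebra is invertible. Its powers $U^m=1_{\mathcal It^m\mathcal I}$, $m\ge1$, are supported on strongly regular elements. Choose a small level $K^{p,w}$ at which $\pi^0$ has fixed vectors. We apply \eqref{eq:frob} to $h_m=U^m\otimes1_{K^{p,w}}$, multiplied by arbitrary spherical functions at the remaining unramified places.

Each $f^H$ is cuspidal at two real places of $F'$, and can be taken with strongly regular support at $w$. The same is true of its further transfers. For such functions the discrete part of the trace formula equals the strongly regular elliptic part \cite[\S7]{A1}. The stable versions of the two parts satisfy the same inductive relation, by \eqref{eq:stf} and \cite[\S9]{K2}. Therefore $ST^H_{\el}(f^H)=S^H_{\disc}(f^H)$.

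By linear independence of the characters of the spherical Hecke algebra, we can take the part of \eqref{eq:frob} which belongs to $c$. Lemma \ref{lem:pos} removes the terms with $H\ne G^*$, and identifies the remaining term with \eqref{eq:pos}. Using \eqref{eq:sat}, we obtain for each $m\ge1$ and all large $j$
\begin{multline}\label{eq:key}
\sum_i(-1)^i\tr\bigl(\Phi_{\mathfrak p}^j\times h_m\mid H^i(\Sh,V)^{K_p}[c]\bigr)\\
=C\sum_{\pi}m_{\disc}(\pi)\dim(\pi_f^{p,w})^{K^{p,w}}\,\tr(U^m\mid\pi_w^{\mathcal I})\;q^{jd/2}\tr r_{-\mu}\bigl(c(\pi_p)^{rj}\bigr).
\end{multline}
Here $C\ne0$, and $\pi$ runs over the discrete representations of $G^*$ which belong to $(\chi,c)$ and have vectors fixed by $K_p\mathcal IK^{p,w}$. This is a finite set which contains $\pi^0$.

\medskip
\emph{Step 3: purity.} By Matsushima's formula and Lemma \ref{lem:real}, only discrete series contribute to $H^*(\Sh,V)$. So the cohomology is concentrated in degree $d$.

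For large $p$ the Shimura variety has a smooth projective model over which $V$ extends. On each geometric component $V$ is irreducible, since the arithmetic groups are Zariski dense in the derived group. Its determinant comes from the abelianization of $G$, which is compact at infinity, and so has weight zero. By Lafforgue's theorem \cite[Th\'eor\`eme VII.6]{L}, $V$ is pure of weight zero. By Deligne's theorem \cite{D2}, the eigenvalues of $\Phi_{\mathfrak p}$ on $H^d(\Sh,V)^{K_p}$ have absolute value $q^{d/2}$.

The differences of the weights of $r_{-\mu}$ span the roots of the two factors of $\widehat G$ above $\tau$. Since $\pi^0_p$ is not tempered above $v$, the operator $r_{-\mu}(c(\pi^0_p)^r)$ has an eigenvalue $\beta$ with $|\beta|\ne1$. Compare the coefficients of $(q^{d/2}\beta)^j$ in \eqref{eq:key}. We find
\[
\sum_\pi a(\pi)\tr(U^m\mid\pi_w^{\mathcal I})=0\qquad(m\ge1),
\]
with all $a(\pi)\ge0$ and $a(\pi^0)>0$. The left side is a nonempty sum of $m$-th powers of nonzero numbers, with positive coefficients. It cannot vanish for every $m$. This contradiction proves the proposition.
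\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:isog}(1), property (R) for a reductive group follows from (R) for the simple factors of the simply connected cover of its derived group. When there are discrete series, these are restrictions of scalars of absolutely simple groups over totally real fields. Proposition \ref{prop:main} and induction on the number of roots therefore give (R) for all classical groups. The same proposition gives (R) for adjoint groups of type $E_7$. Proposition \ref{prop:e6} then gives it in type $E_6$.

The descendants of a group of rank two are classical. By Lemma \ref{lem:pos} and Proposition \ref{prop:tw}, a counterexample in type $G_2$ would give one in type $D_4$. So (R) holds in type $G_2$. The descendants of a group of rank four have only classical factors and factors of type $G_2$. In the same way a counterexample in type $F_4$ would give one in type $E_6$. So (R) holds in type $F_4$.

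Now pull $\pi$ back to the simple factors of the simply connected cover of the derived group of $G$. For a factor of type $E_7$, pass to the adjoint group by Lemma \ref{lem:isog}(2). The class on each factor is tempered, and hence so is the class of $\pi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bound}]
Only finitely many discrete representations $\pi$ have component $\pi_\R$ and a nonzero $K$-fixed vector. For almost all $p$, all their components $\pi_p$ are tempered, and so are weakly contained in $L^2(G(\Q_p))$. Hence $\|\pi_p(h)\|\le\|h\|_{\mathrm{reg}}$, and both inequalities follow.
\end{proof}

\end{document}
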